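\documentclass[11pt,a4paper,oneside]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage[margin=3cm]{geometry}

\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\card}{card}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Log}{Log}
\newcommand{\Gm}{\mathbb{G}_{\mathrm{m}}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\norm}[1]{\lVert#1\rVert}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[Mordell--Lang for tori with the optimal exponent]{The Mordell--Lang theorem for tori with the optimal exponent of the degree}
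\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a subvariety of $\Gm^n$ defined in degree $\delta$ has at most $c_n^{r+1}\delta^n(\log 3\delta)^{n^4}$ maximal cosets meeting a given subgroup of rank $r$, where $c_n$ depends only on $n$. We also give a bound in terms of the volume of a Newton polytope.

Up to the logarithmic factor, this extends the bounds conjectured by Ruppert and by Aliev and Smyth from torsion points to all groups of finite rank. The exponent of $\delta$ is optimal and, for large $n$, so is the exponential growth in $r$.
\end{abstract}

\maketitle

\section{Introduction}

A \emph{coset} of the complex torus $\Gm^n$ is a translate of a subtorus; points are cosets of dimension zero. Given a subvariety $V\subset\Gm^n$, possibly reducible, and a subset $\Gamma\subset\Gm^n$, we write $\cM(V,\Gamma)$ for the set of cosets that are contained in $V$, are maximal with this property, and meet $\Gamma$. The Mordell--Lang conjecture for tori, proved by Laurent \cite{Lau84}, says that this set is finite when $\Gamma$ is a subgroup of finite rank $r=\dim_{\mathbb Q}(\Gamma\otimes\mathbb Q)$. This article is concerned with its size.

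In rank zero the dependence on $V$ is understood. Ruppert \cite{Rup93} conjectured that the number of isolated torsion points of a hypersurface is at most a constant times the product of its partial degrees. After the work of Beukers and Smyth on curves \cite{BS02}, Aliev and Smyth \cite{AS12} proposed the volume of the Newton polytope instead. If $V$ is defined by polynomials of degree at most $\delta$, both conjectures predict $O(\delta^n)$ points, as if these were the solutions of a system of $n$ equations of degree $O(\delta)$. Amoroso and Viada \cite{AV09} obtained this up to a power of $\log\delta$, and Mart\'inez \cite{Mar15} proved the two conjectures.

The bounds in positive rank are much larger. Evertse, Schlickewei and Schmidt \cite{ESS02} treated linear equations, and their bound was improved in \cite{AV09}. For general $V$, R\'emond \cite{Rem02} covered $V\cap\Gamma$ by a number of cosets of the shape
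\begin{equation}\label{remond}
(2\deg V)^{c(n)(r+1)},
\end{equation}
with a large explicit $c(n)$. Bounds $c(n,\deg V)^{r+1}$ are now known for abelian varieties, by Gao, Ge and K\"uhne \cite{GGK}, and for semiabelian varieties, by Han, Luo and Yu \cite{HLY}. In all these bounds the base of the exponential is allowed to grow with the degree.

We prove that the exponent of the degree is the same in every rank as in rank zero. Below, $c_n$ denotes a constant depending only on $n$, which may change from one statement to the next. We write $h$ for the absolute logarithmic Weil height on $\Gm^n\subset\mathbb P^n$ and, for $\Gamma\subset\Gm^n(\Qb)$, we put
\[
\Gamma(\varepsilon)=\{xy \mid x\in\Gamma,\ y\in\Gm^n(\Qb),\ h(y)\le\varepsilon\}.
\]

\begin{theorem}\label{main}
Let $V\subset\Gm^n$ be defined by complex polynomials of degree at most $\delta\ge1$, and let $\Gamma$ be a subgroup of rank at most $r$. Put
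\[
\theta=c_n^{r+1}\,\delta\,(\log 3\delta)^{n^3}.
\]
Then
\[
\sum_{B\in\cM(V,\Gamma)}\theta^{\dim B}\deg B\ \le\ \sum_X\theta^{\dim X}\deg X\ \le\ \theta^n,
\]
where $X$ runs over the irreducible components of $V$. If $V$ is defined over $\Qb$ and $\Gamma\subset\Gm^n(\Qb)$, the same holds with $\Gamma(1/\theta)$ in place of $\Gamma$.
\end{theorem}

The last assertion is a quantitative form of the ``Mordell--Lang plus Bogomolov'' theorem of Poonen \cite{Poo99}. For $r=0$ it is the theorem of Amoroso and Viada, apart from the constants. Since an irreducible $V$ is defined in degree $\deg V$, we can compare Theorem \ref{main} directly with \eqref{remond}.

\begin{corollary}\label{cordeg}
If $V$ is irreducible of dimension $d$ and $\Gamma$ has rank at most $r$, then
\[
\card\cM(V,\Gamma)\le c_n^{r+1}(\deg V)^{d+1}(\log(3\deg V))^{n^4}.
\]
\end{corollary}

For instance, a plane curve of degree $\delta$ that contains no coset of dimension one has at most $c^{r+1}\delta^{2}(\log3\delta)^{8}$ points in a group of rank $r$, with $c$ absolute.

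Our second result takes the shape of the equations into account. For a lattice polytope $\Delta\subset\RR^n$ and a variety $W$ of pure dimension $d$, let $\deg_\Delta W$ be the number of common zeros on $W$ of $d$ general Laurent polynomials with support in $\Delta$.

\begin{theorem}\label{polytope}
Let $\Delta\subset\RR^n$ be a lattice polytope of dimension $n$, let $V\subset\Gm^n$ be defined by Laurent polynomials with support in $\Delta$, and let $\Gamma$ be a subgroup of rank at most $r$. Then
\[
\sum_{B\in\cM(V,\Gamma)}\deg_\Delta B\ \le\ c_n^{r+1}\vol(\Delta)\,\big(\log(3+\vol(\Delta))\big)^{n^4}.
\]
\end{theorem}

One consequence is an almost linear bound for the number of zeros of certain linear recurrences.

\begin{corollary}\label{corsml}
Let $\alpha_1,\dots,\alpha_n\in\CC^\times$ be multiplicatively independent, and let $f\ne0$ have support in a lattice polytope $\Delta$ of dimension $n$. Then $f(\alpha_1^k,\dots,\alpha_n^k)=0$ for at most $c_n\vol(\Delta)(\log(3+\vol(\Delta)))^{n^4}$ integers $k$.
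\end{corollary}

Section \ref{secex} shows that these bounds are close to the truth. We have not removed the logarithms, so for torsion points \cite{Mar15} remains sharper, and we have not computed $c_n$.

\medskip

The proof constructs, for an irreducible variety $X$ which is not a coset, a hypersurface of degree about $\delta$ that contains $X\cap\Gamma$ but not $X$ (Theorem \ref{interp}). As in Vojta's method, we cover $\Gamma\otimes\RR$ by balls and cones. The difficulty is to make their relative radii and their angles independent of the degree.

The new geometric ingredient is Proposition \ref{gap}. It gives a box of exponents adapted to $X$ such that, in every direction, $X$ satisfies an equation whose support has a gap proportional to the width of the box. These equations persist on all subvarieties of $X$ outside one hypersurface of degree $O(\delta)$. From them we deduce an inequality of Vojta type whose angle depends only on $n$ (Theorem \ref{vojta}), and a gap principle of the same quality (Lemma \ref{mumford}).

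The other ingredients have known sources. Weighted bases of monomials are used as by Faltings and W\"ustholz \cite{FW94} and by Evertse and Ferretti \cite{EF02}. The descent through the product theorem is that of Faltings \cite{Fal91} and R\'emond \cite{Rem02}. The determinant in Lemma \ref{mumford} is the usual gap principle of the quantitative subspace theorem, and a similar choice of origin occurs in \cite{Rem02,HLY}. The treatment of small points and the final induction come from \cite{AV09}, and the passage to polytopes by an isogeny follows \cite{Mar15}.

\section{Preliminaries}

We work over $\Qb$ until the end of the proof of Proposition \ref{induction}. The constants in $\ll$, $\asymp$ and $O(\cdot)$ depend only on $n$, unless otherwise stated.

\subsection{Convex bodies and homomorphisms}

A \emph{body} is a convex polytope $Q\subset\RR^n$, symmetric about the origin, with rational vertices and non-empty interior. We dilate bodies only by rational factors, and we put $|Q|=\card(Q\cap\ZZ^n)$. Two bodies are \emph{comparable} if each lies in an $O(1)$-dilate of the other.

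A \emph{box} is a body of the form $\prod[-d_j,d_j]$ in the coordinates given by some basis of $\ZZ^n$. It is \emph{integral} if the $d_j$ are integers. By John's theorem and lattice basis reduction, every body $Q$ lies in a comparable box. If $Q\cap\ZZ^n$ spans $\RR^n$, then all $d_j\ge1$, so this box can be taken integral.

For $A\subset\RR^n$, let $\cL(A)$ be the space of Laurent polynomials with support in $A$. For a variety $X$ with ideal $I(X)$, let $H_X(A)$ be the dimension of the image of $\cL(A)$ in the coordinate ring $\Qb[X]$. It does not change when $A$ is translated by a lattice vector. We put $\rho_X(Q)=H_X(Q)/|Q|$.

\begin{lemma}\label{cover}
Let $Q\subset P$ be bodies and $\lambda\ge1$. Then
\[
|\lambda Q|\ll\lambda^n|Q|,\qquad H_X(\lambda Q)\ll\lambda^nH_X(Q),\qquad \rho_X(P)\ll\rho_X(Q).
\]
\end{lemma}

\begin{proof}
Take a maximal subset $\mathcal E\subset P\cap\ZZ^n$ in which no two distinct points differ by an element of $Q$. The sets $e+Q$, for $e\in\mathcal E$, cover $P\cap\ZZ^n$. Hence $|P|\le\card(\mathcal E)|Q|$ and $H_X(P)\le\card(\mathcal E)H_X(Q)$. The sets $e+\frac12Q$ are disjoint and lie in $2P$. For $P=\lambda Q$, comparing volumes gives $\card\mathcal E\le(4\lambda)^n$, which proves the first two estimates. In general, counting lattice points gives $\card\mathcal E\le|2P|/|\frac12Q|\ll|P|/|Q|$.
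\end{proof}

Let $X$ be irreducible of dimension $d$. The toric degree $\deg_QX$ is an intersection number of nef divisors on a toric variety (see \cite{Ful93}). It is increasing in $Q$ and homogeneous of degree $d$, and so it extends to all bodies. We put
\[
\sigma_X(Q)=\deg_Q(X)/\vol(Q).
\]
Thus $\sigma_X(\lambda Q)=\lambda^{d-n}\sigma_X(Q)$, and $\sigma_X(Q)\asymp\sigma_X(P)$ for comparable $P$ and $Q$. The divisor attached to a segment has square zero. Hence, for a rational basis $q_1,\dots,q_n$ and $\Pi(t)=\sum t_j[-q_j,q_j]$, multilinearity gives
\begin{equation}\label{multilinear}
\sigma_X(\Pi(t))=\sum_{\card J=n-d}m_J\prod_{j\in J}t_j^{-1},
\end{equation}
where $J\subset\{1,\dots,n\}$ and the $m_J\ge0$ do not depend on $t$.

\begin{lemma}\label{twobodies}
For bodies $Q\subset P$ and $\lambda\ge1$ we have $\sigma_X(\lambda Q\cap P)\ll\sigma_X(P)+\sigma_X(Q)/\lambda$.
\end{lemma}

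\begin{proof}
Diagonalize the John ellipsoids of $P$ and $Q$ simultaneously, and approximate the resulting basis by a rational one. Then $P$ is comparable to $\Pi(1,\dots,1)$, and $Q$ to some $\Pi(t)$ with all $t_j\le1$. So $\lambda Q\cap P$ is comparable to $\Pi(t')$, where $t_j'=\min(\lambda t_j,1)$. Since $\prod_{J}t'_j\ge\min(1,\lambda\prod_Jt_j)$, the claim follows from \eqref{multilinear}.
\end{proof}

To an integral box $Q=\prod[-d_j,d_j]$ we attach the number $E=d_1\cdots d_n$ and the isogeny
\begin{equation}\label{isogeny}
\varphi(x)=(x_1^{E/d_1},\dots,x_n^{E/d_n}),
\end{equation}
of degree $E^{n-1}$. For $f\in\cL(Q)$, the pull-back $\varphi^*f$ is a monomial times a polynomial of degree at most $2nE$. For $X$ of pure dimension $d$, the projection formula gives
\begin{equation}\label{projection}
E^{d}\deg\varphi^{-1}(X)\le E^{n-1}\deg_QX\le(2nE)^d\deg\varphi^{-1}(X).
\end{equation}
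Every Laurent polynomial has a unique expression
\begin{equation}\label{split}
f=\sum_{0\le a_j<E/d_j}x^a\varphi^*f_a,
\end{equation}
and $f$ vanishes on $\varphi^{-1}(X)$ if and only if all the $f_a$ vanish on $X$.

\subsection{Hilbert function}

Let $H(X;\nu)$ be the Hilbert function of the closure of $X$ in $\mathbb P^n$. We use the bounds of Chardin \cite{Cha89} and of Chardin and Philippon \cite[Corollaire 3]{CP99}.

\begin{theorem}\label{hilbert}
If $X$ has pure dimension $d$, then $H(X;\nu)\le\binom{\nu+d}{d}\deg X$. If moreover $X$ is a union of components of a variety defined in degree at most $\delta$, then
\[
H(X;\nu)\ge\binom{\nu+d-m}{d}\deg X\qquad\text{for }\nu>m=(n-d)(\delta-1).
\]
\end{theorem}

We say that a body $Q$ \emph{isolates} an irreducible variety $X$ if $X$ is a component of the zero set of $I(X)\cap\cL(Q)$. If this holds and the stabilizer of $X$ is finite, then $Q\cap\ZZ^n$ spans $\RR^n$. Otherwise the zero set, and so each of its components, would be invariant under a non-trivial subtorus.

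\begin{lemma}\label{density}
Let $X$ be irreducible. Then $\rho_X(Q)\ll\sigma_X(Q)$ for every body $Q$. If $X$ has finite stabilizer and $Q$ isolates $X$, then $\rho_X(Q)\asymp\sigma_X(Q)$ and $H_X(Q)\asymp\deg_QX$.
\end{lemma}

\begin{proof}
By Lemma \ref{cover} we may replace $Q$ by a comparable box containing it. Rounding up the $d_j$ multiplies $|Q|$ by at most $3^n$, does not decrease $H_X$, and does not increase $\sigma_X$, by \eqref{multilinear}. Under the second hypothesis it even gives a comparable box. So for both assertions we may assume that $Q$ is an integral box, and then $|Q|\asymp\vol(Q)$.

Put $\widetilde X=\varphi^{-1}(X)$. By \eqref{split} and Lemma \ref{cover},
\[
E^{n-1}H_X(Q)=H_{\widetilde X}\Big(\prod_j[-E,E+E/d_j-1]\Big)\asymp H(\widetilde X;4n^2E).
\]
By Theorem \ref{hilbert}, the right side is $\ll E^d\deg\widetilde X$. If $Q$ isolates $X$ it is also $\gg E^d\deg\widetilde X$, as we may take $\delta=2nE$. We conclude by \eqref{projection}.
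\end{proof}

\subsection{Heights}

We write $\sum_v$ for the sum over the places of a sufficiently large number field $\mathbb K$, with weights $[\mathbb K_v:\mathbb Q_v]/[\mathbb K:\mathbb Q]$. The height of a polynomial, or of a linear equation, is the Weil height of the projective point formed by its coefficients.

For an irreducible $Y$, let $\eta(Y)$ be one plus the essential minimum of $h$ on $Y$. The points of height at most $\eta(Y)$ are dense in $Y$. By Zhang's inequalities \cite[Theorem 5.2]{Zha95}, $\eta(Y)\asymp1+h_F(Y)/\deg Y$, where $h_F$ is the Faltings height of the closure in $\mathbb P^n$. We need two standard facts.

\begin{itemize}
\item[(H1)] Let $f\notin I(Y)$ be a polynomial of degree at most $t\ge1$. Every component $Y'$ of $Y\cap Z(f)$ satisfies $\deg Y'\le t\deg Y$ and $\eta(Y')\ll(t\eta(Y)+h(f))\deg Y$.
\item[(H2)] If $I(Y)$ contains a non-zero polynomial of degree at most $t$, then it contains one of degree at most $t$ and height at most $(2t)^{O(1)}\eta(Y)$. For $Y\ne\Gm^n$ one can take $t=\deg Y$.
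\end{itemize}

The first is the geometric and arithmetic B\'ezout inequality \cite{BGS94}. The second follows by applying Cramer's rule to the conditions of vanishing at the points of height at most $\eta(Y)$.

We also use three theorems, stated in weakened forms. The first is the absolute Siegel lemma \cite[Lemme 4.7]{DP99}.

\begin{theorem}\label{siegel}
Consider a system of homogeneous linear equations over $\Qb$ in $M\ge2$ unknowns, each of height at most $h_0$. If its space of solutions has dimension $l\ge1$, there is a non-zero solution of height at most $\frac Ml(h_0+\log M)+\log M$.
\end{theorem}

The second is Evertse's explicit form of Faltings' product theorem \cite[\S1, Corollary]{Eve95}, with heights expressed through $\eta$.

\begin{theorem}\label{product}
For $m\ge2$ there is $\kappa=\kappa(m,n)$ with the following property. Let $G\neq0$ be a polynomial in $m$ blocks of variables. Suppose that the $i$-th block has $n_i$ variables, $1\le n_i\le n$, and that $G$ has degree at most $k_i$ in it. Let $0<\iota\le1/2$, and assume $k_i/k_{i+1}\ge\iota^{-\kappa}$ for $i<m$. Suppose that all derivatives of $G$ of orders $(\nu_1,\dots,\nu_m)$ with $\sum|\nu_i|/k_i\le\iota$ vanish at $(y_1,\dots,y_m)\in\prod\Gm^{n_i}$. Then some $y_i$ lies on an irreducible variety $Z\subsetneq\Gm^{n_i}$ with
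\[
\deg Z\le\iota^{-\kappa},\qquad k_i\eta(Z)\le\iota^{-\kappa}(k_1+h(G)).
\]
\end{theorem}

The third is due to Amoroso and Viada \cite[Theorem 2.1]{AV09}.

\begin{theorem}\label{AV}
Let $X$ be an irreducible component of a variety defined in degree at most $\delta$, and assume that $X$ is not a coset. Let $\vartheta\ge c_n\delta(\log3\delta)^{n(n-1)}$. Then some polynomial $g\notin I(X)$ of degree at most $\vartheta$ vanishes at all points of $X$ of height at most $1/\vartheta$.
\end{theorem}

\section{Equations with a gap}

A variety that is invariant under a one-parameter subgroup has an ideal graded by the corresponding linear form $\ell$. The next result is a strong negation of this property, in all directions at once and with constants independent of the degree.

\begin{proposition}\label{gap}
There is an integer $K=K(n)$ with the following property. Let $X$ be irreducible with finite stabilizer, and isolated by a body $P$. Then $X$ is isolated by an integral box $Q\subset O(1)P$ such that, for every rational linear form $\ell$ with $\max_Q\ell=1$, there are $f_+,f_-\in\cL(KQ)$ satisfying
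\begin{equation}\label{gapeq}
f_+-f_-\in I(X),\qquad f_+\notin I(X),\qquad \min_{\supp f_+}\ell\ \ge\ 1+\max_{\supp f_-}\ell .
\end{equation}
\end{proposition}

\begin{proof}
Write $\sigma=\sigma_X$. Let $C_0\ge1$ be an integer admissible as the constant in Lemma \ref{twobodies}, and put $P'=2C_0P$. As $\dim X<n$, we have $C_0\sigma(P')\le\sigma(P)/2$. Consider the family of bodies
\[
\mathcal C=\{S\subset P'\mid\sigma(S)\le\sigma(P)\},
\]
which contains $P$.

\emph{Step 1. There is an integer $k_0=k_0(n)$ such that $k_0S$ isolates $X$ for every $S\in\mathcal C$.}
Suppose that $kS$ does not isolate $X$, for some integer $k\geq1$. Then there is an irreducible $X'\supsetneq X$ with $H_{X'}(kS)=H_X(kS)$. By Lemmas \ref{cover} and \ref{density},
\[
\rho_{X'}(kP')\ll\rho_{X'}(kS)=\rho_X(kS)\ll\sigma(kS)\le\sigma(kP)\ll\rho_X(kP).
\]
Hence $H_{X'}(2kP)\ll H_X(kP)$. On the other hand, some $f\in I(X)\cap\cL(P)$ does not vanish on $X'$. Multiplication by $f$ is injective on $\Qb[X']$, so
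\[
H_{X'}(jP)\ge H_{X'}((j-1)P)+H_X(jP).
\]
Summing over $k<j\le2k$ gives $H_{X'}(2kP)\ge kH_X(kP)$. Thus $k\ll1$.

\emph{Step 2. A body of almost minimal volume has the required equations.}
By Step 1, $k_0S$ contains $n$ independent lattice vectors for each $S\in\mathcal C$. So the volumes in $\mathcal C$ have a positive infimum. Choose $Q_0\in\mathcal C$ whose volume is less than twice this infimum. Let $\ell$ be rational with $\max_{Q_0}\ell=1$, let $t\ge1$ be an integer, and put $k=k_0t$. Suppose that \eqref{gapeq} has no solution in $\cL((2n+4)kQ_0)$. We show that $t\ll1$.

Consider the slab $S=Q_0\cap\{|\ell|\le1/t\}$. The volume of a section $Q_0\cap\{\ell=s\}$ is non-increasing in $|s|$, and is at least $(1-|s|)^{n-1}$ times that of the central section. Hence
\begin{equation}\label{slab}
1/t\le\vol(S)/\vol(Q_0)\le n/t.
\end{equation}
The body $kS$ contains $k_0Q_0$, so it isolates $X$, and $|\ell|\le k_0$ on it.

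Every point of $\RR^n$ lies in $\ZZ^n+nk_0Q_0$. Approximating a point of $(n+3)k_0Q_0$ where $\ell$ is maximal, we find a lattice vector $b\in(2n+3)k_0Q_0$ with $\ell(b)\ge3k_0$. The translates $jb+kS$, for $0\le j<t$, lie in $(2n+4)kQ_0$, and the ranges of $\ell$ on them are at distance at least $1$ from each other.

The images of the spaces $\cL(jb+kS)$ in $\Qb[X]$ are then in direct sum. Indeed, suppose that $\sum f_j\in I(X)$ with $f_j\in\cL(jb+kS)$, and that $j$ is the largest index with $f_j\notin I(X)$. Then $f_+=f_j$ and $f_-=-\sum_{i<j}f_i$ solve \eqref{gapeq}. Therefore
\[
tH_X(kS)\le H_X((2n+4)kQ_0)\ll H_X(kQ_0).
\]
By Lemma \ref{density} and homogeneity, $t\deg_SX\ll\deg_{Q_0}X$. With \eqref{slab}, this gives $\sigma(S)\le C_1\sigma(Q_0)$ for an integer $C_1=C_1(n)$, which does not depend on $t$.

Put $\lambda=2C_0C_1$ and $S'=\lambda S\cap P'$. By Lemma \ref{twobodies},
\[
\sigma(S')\le C_0\sigma(P')+C_0\sigma(S)/\lambda\le\sigma(P).
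\]
So $S'\in\mathcal C$, while $\vol(S')\le n\lambda^n\vol(Q_0)/t$. The choice of $Q_0$ forces $t<2n\lambda^n$. Taking $t=2n\lambda^n$, we see that \eqref{gapeq} is solvable in $\cL(O(1)Q_0)$ whenever $\max_{Q_0}\ell=1$.

\emph{Step 3.} Let $Q$ be an integral box with $k_0Q_0\subset Q\subset C_2Q_0$, where $C_2=C_2(n)$ is an integer. If $\max_Q\ell=1$, then $\max_{Q_0}\ell\ge1/C_2$. So Step 2 gives a pair $f_\pm$ whose gap for $\ell$ is at least $1/C_2$. The pair $f_+^{C_2},f_-^{C_2}$ satisfies \eqref{gapeq}.
\end{proof}

From here to Proposition \ref{key}, we fix $X$ and $Q$ as in Proposition \ref{gap}, with $\dim X>0$; in particular $n\ge2$. We use coordinates in which $Q=\prod[-d_j,d_j]$, and we put
\[
D=|Q|,\qquad \bar a=(a_1/d_1,\dots,a_n/d_n)\quad\text{for } a\in\ZZ^n .
\]
The linear form $a\mapsto\langle w,\bar a\rangle$ has maximum $\norm w_1$ on $Q$. Choose a $1/(4K)$-net of $O(1)$ rational points in the sphere $\norm w_1=1$, and a pair $f_\pm$ for each of them. Let $f_0$ be the product of the corresponding $f_+$. Then $f_0\in\cL(O(1)Q)$ and $f_0\notin I(X)$. For every real $w$ with $\norm w_1=1$, one of the chosen pairs has a gap of at least $1/2$ for the form $\langle w,\bar a\rangle$. These data can be transported to any translate of $X$.

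A \emph{$k$-basis} of a variety $Y$ is a set $A\subset kQ\cap\ZZ^n$ whose monomials form a basis of the image of $\cL(kQ)$ in $\Qb[Y]$. Its \emph{barycentre} is
\[
\beta(A)=\frac1{k\card A}\sum_{a\in A}\bar a\ \in[-1,1]^n.
\]

\begin{lemma}\label{state}
There is $\gamma=\gamma(n)\in(0,1]$ with the following property. Let $Y\subset X$ be irreducible and not contained in $Z(f_0)$, and let $k>K$ be an integer. Then the convex hull of the barycentres of the $k$-bases of $Y$ contains a cube $z+[-\gamma,\gamma]^n$.
\end{lemma}

\begin{proof}
By John's theorem, it suffices to show that this hull has width $\gg1$ in every direction $w$ with $\norm w_1=1$. Let $\cU$ be the image of $\cL(kQ)$ in $\Qb[Y]$, and $N=\dim\cU$. Let $\cU^{\le t}$ and $\cU^{>t}$ be the subspaces spanned by the monomials with $\langle w,\bar a\rangle\le t$ and with $\langle w,\bar a\rangle>t$. Their sum is $\cU$. Selecting monomials greedily, by increasing and by decreasing weight, gives $k$-bases $A^-$ and $A^+$ such that
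\[
kN\langle w,\beta(A^+)-\beta(A^-)\rangle
=\int_{-k}^k(\dim\cU^{>t}+\dim\cU^{\le t}-N)\,dt
=\int_{-k}^k\dim(\cU^{\le t}\cap\cU^{>t})\,dt .
\]
Take one of the chosen pairs $f_\pm$ with a gap of at least $1/2$ for $w$, and put $j=\lfloor k/(K+1)\rfloor$. For $g\in\cL(jQ/8)$, the polynomials $gf_+^j$ and $gf_-^j$ belong to $\cL(kQ)$ and agree on $Y$. Their supports lie on opposite sides of an interval of weights of length $j/4$, which does not depend on $g$. Since $f_+\notin I(Y)$, on this interval the integrand is at least $H_Y(jQ/8)$, which is $\gg N$ by Lemma \ref{cover}. As $j\gg k$, the width is $\gg1$.
\end{proof}

\section{Points of large height}

For $x\in\Gm^n(\Qb)$ put $\Log_v(x)=(d_j\log|x_j|_v)_{j}\in\RR^n$. Then
\[
\log|x^a|_v=\langle\Log_v(x),\bar a\rangle,\qquad\sum_v\Log_v(x)=0.
\]
The families $\Log(x)=(\Log_v(x))_v$ span a real vector space, which we equip with the norm $\sum_v\norm{\cdot}_1$. We write
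\[
\norm x=\norm{\Log(x)}=2\sum_jd_jh(x_j),\qquad\text{so that}\quad h(x)\le\norm x\le Dh(x).
\]

\begin{theorem}\label{vojta}
Let $\epsilon=\gamma/24$. There are integers $m\ge2$ and $C_*\ge1$, depending only on $n$, such that no points $x_1,\dots,x_m\in X\setminus Z(f_0)$ satisfy all the conditions
\[
\norm{x_1}\ge D^{C_*}\eta(X),\qquad
\norm{x_{i+1}}\ge D^{C_*}\norm{x_i},\qquad
\Big\lVert\frac{\Log(x_i)}{\norm{x_i}}-\frac{\Log(x_1)}{\norm{x_1}}\Big\rVert\le\epsilon .
\]
\end{theorem}

\begin{proof}
Fix an $\epsilon$-net $\mathcal N$ in the sphere $\norm w_1=1$, of cardinality $s\ll1$, and put $m=\lceil32s/\gamma^2\rceil$. Suppose that such points exist, and write $R_i=\norm{x_i}$. For a large real number $T$, choose integers $k_i>K$ with
\[
T\le k_iR_i\le(1+\epsilon)T .
\]
Put $U=k_1\eta(X)$. Then
\begin{equation}\label{sizes}
k_i\le U\le2D^{-C_*}T\le T,\qquad k_i/k_{i+1}\ge D^{C_*}/2 .
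\end{equation}

\textsc{Claim.} For every $A\ge1$ there is $A'\ge A$, depending only on $A$ and $n$, such that the following holds if $C_*\ge A'$. Let $Y_1,\dots,Y_m\subset X$ be irreducible, with
\begin{equation}\label{descent}
x_i\in Y_i,\qquad\deg Y_i\le D^A,\qquad k_i\eta(Y_i)\le D^AU .
\end{equation}
Then one of the $Y_i$ can be replaced by a proper irreducible subvariety so that \eqref{descent} holds with $A'$ in place of $A$.

Since $Q$ isolates $X$, we have $\deg X\le D^n$. So \eqref{descent} holds for $Y_i=X$ and $A=n$. If $C_*$ is large enough in terms of $n$, the claim can be applied $mn$ times in succession. This is absurd, because $m\dim X<mn$.

We now prove the claim. Write $a\preceq b$ if $a\le D^{C}b$ for some $C$ depending only on $A$ and $n$, and not on $C_*$. By (H1), it suffices to find an index $i$ and a polynomial $g$ with
\begin{equation}\label{cut}
g\notin I(Y_i),\qquad g(x_i)=0,\qquad\deg g\preceq1,\qquad k_ih(g)\preceq U .
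\end{equation}
No $Y_i$ is a point. Otherwise $T\le k_iR_i\preceq k_i\eta(Y_i)\preceq U$, which contradicts \eqref{sizes} for large $C_*$.

\emph{Step 1. Local expansions.}
Let $X_{i1},\dots,X_{in}$ be the coordinates on the $i$-th copy of $\Gm^n$, and write $x_i=(x_{i1},\dots,x_{in})$. Choose a set $I_i$ such that the $X_{il}$ with $l\in I_i$ form a transcendence basis on $Y_i$. For $j\notin I_i$, let $g_{ij}$ be the irreducible equation relating $X_{ij}$ to them. By (H2), applied to a projection of $Y_i$, we have $\deg g_{ij}\preceq1$ and $k_ih(g_{ij})\preceq U$. If some $\partial g_{ij}/\partial X_{ij}$ vanishes at $x_i$, it satisfies \eqref{cut}. We assume from now on that none does.

Then $Y_i$ is smooth at $x_i$, with local parameters $t_{il}=X_{il}/x_{il}-1$ for $l\in I_i$. For $j\notin I_i$, put $y=X_{ij}/x_{ij}-1$. After division by the coefficient of $y$, the equation $g_{ij}=0$ becomes
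\[
y-\Phi_{ij}(t_i,y)=0,
\]
where each monomial of $\Phi_{ij}$ is divisible by $y^2$ or by some $t_{il}$. By \eqref{sizes}, the polynomial $y-\Phi_{ij}$ has height $\preceq h(g_{ij})+h(x_i)+1\preceq R_i$.

Let $e_v=2$ at archimedean places and $e_v=1$ at the others. We measure a polynomial or a power series by the sum of the absolute values of its terms in the first case, and by their maximum in the second. Let $M_{iv}\ge e_v$ be $e_v$ times the largest of the resulting norms, on the unit polydisc, of the polynomials $y-\Phi_{ij}$. Then
\begin{equation}\label{radius}
\sum_v\log M_{iv}\preceq R_i .
\end{equation}
Now give each $t_{il}$ the size $M_{iv}^{-2}$. If a series $y$ has norm at most $M_{iv}^{-1}$, then so has $\Phi_{ij}(t_i,y)$. Iteration from $y=0$ shows that the formal solution has norm at most $M_{iv}^{-1}$. Consequently, for all $j$, the expansions of $(X_{ij}/x_{ij})^{\pm1}$ have norm at most $e_v$.

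\emph{Step 2. An auxiliary function.}
Put $Y=Y_1\times\dots\times Y_m$, $N_i=H_{Y_i}(k_iQ)$ and $N=\prod N_i$. Note that $\log N\preceq U$. As $f_0(x_i)\ne0$, Lemma \ref{state} applies to $Y_i$ and $k_i$. It gives $z_i\in[-1,1]^n$ and, for each $w\in\mathcal N$, a $k_i$-basis $A_i^w$ with $\langle w,\beta(A_i^w)-z_i\rangle\le-\gamma$.

Call $a=(a_1,\dots,a_m)\in\prod A_i^w$ \emph{$w$-good} if
\[
\sum_i\langle w,\bar a_i/k_i-z_i\rangle\le-\tfrac34\gamma m .
\]
For a uniformly random $a$, the summands are independent, with mean at most $-\gamma$ and variance at most $1$. By Chebyshev's inequality, the proportion of tuples that are not $w$-good is at most $16/(\gamma^2m)\le1/(2s)$.

We look for polynomials $F_w$, for $w\in\mathcal N$, supported on the $w$-good tuples and all equal on $Y$. Choose $N_i$ points of $Y_i$, of height at most $\eta(Y_i)$, at which no element of $\cL(k_iQ)\setminus I(Y_i)$ vanishes simultaneously. It is enough to impose the equalities on the product of these sets. This gives $(s-1)N$ linear equations, each of height $\preceq\sum k_i\eta(Y_i)\preceq U$. The number of unknowns lies between $(s-\frac12)N$ and $sN$.

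By Theorem \ref{siegel}, there is a non-zero solution $(F_w)_w$ of height $\preceq U$. The monomials indexed by $\prod A_i^w$ are linearly independent on $Y$. So the common restriction $F$ of the $F_w$ to $Y$ is not zero.

\emph{Step 3. The function $F$ vanishes to high order at $x=(x_1,\dots,x_m)$.}
Put $\tau_v=\norm{\Log_v(x_1)}_1/R_1$, so that $\sum_v\tau_v=1$. Choose $w(v)\in\mathcal N$ with $\norm{\Log_v(x_1)/R_1-\tau_vw(v)}_1\le\epsilon\tau_v$. The hypothesis on the directions and the choice of the $k_i$ give
\[
\sum_v\norm{k_i\Log_v(x_i)-T\tau_vw(v)}_1\le3\epsilon T .
\]
If $a$ is $w(v)$-good, then, as $\norm{\bar a_i/k_i-z_i}_\infty\le2$,
\[
\log|x^a|_v\le-\tfrac34\gamma mT\tau_v+2\sum_i\norm{k_i\Log_v(x_i)-T\tau_vw(v)}_1+\sum_ik_i\langle\Log_v(x_i),z_i\rangle .
\]
The last term disappears on summing over $v$. Therefore
\begin{equation}\label{gain}
\sum_v\ \max_{a\ w(v)\text{-good}}\log|x^a|_v\le-\tfrac34\gamma mT+6\epsilon mT=-\tfrac12\gamma mT .
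\end{equation}

Expand $F=\sum b_\nu t^\nu$ at $x$, with $\nu=(\nu_1,\dots,\nu_m)$. At the place $v$ we compute this expansion from $F_{w(v)}$. Let $|F|_v$ be the largest absolute value of a coefficient of any of the $F_w$. Step 1 gives
\[
|b_\nu|_v\le e_v^{\,\log_2N+D\sum k_i}\,|F|_v\,\Big(\max_{a\ w(v)\text{-good}}|x^a|_v\Big)\prod_iM_{iv}^{2|\nu_i|}.
\]
If $b_\nu\ne0$, the product formula, \eqref{radius} and \eqref{gain} yield
\[
T\preceq U+\sum_i|\nu_i|R_i\le2T\Big(D^{-C_*}+\sum_i|\nu_i|/k_i\Big).
\]
For large $C_*$ we conclude that
\begin{equation}\label{index}
b_\nu\neq0\quad\Longrightarrow\quad1\preceq\sum_i|\nu_i|/k_i .
\end{equation}

\emph{Step 4. Passing to a polynomial.}
Let $\mathcal R=\Qb[X_{il}\mid 1\le i\le m,\ l\in I_i]$. Fix one $w$, and scale $F_w$ and the $g_{ij}$ so that each has a coefficient equal to $1$. Let $q_{ij}\in\mathcal R$ be the leading coefficient of $g_{ij}$ in $X_{ij}$. The function
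\[
\widetilde F=F_w\prod_i\Big(\prod_jX_{ij}^{k_id_j}\prod_{j\notin I_i}q_{ij}^{2k_id_j}\Big)
\]
on $Y$ is a polynomial in the variables of $\mathcal R$, the $q_{ij}$ and the $q_{ij}X_{ij}$. So it is integral over $\mathcal R$, of degree at most $\prod\deg Y_i\preceq1$. Let $G\in\mathcal R$ be the constant term of its minimal polynomial. Then $G\ne0$, and $F$ divides $G$ in $\Qb[Y]$. Hence the expansion of $G$ also satisfies \eqref{index}.

Up to sign, $G$ is the product of the conjugates of $\widetilde F$. Take any absolute value on $\mathcal R$ and extend it to an algebraic closure of the fraction field. Then $q_{ij}$ and the conjugates of $q_{ij}X_{ij}$ are bounded by the largest coefficient of $g_{ij}$, viewed as a polynomial in $X_{ij}$, up to a factor $2$ in the archimedean case. We apply this to three kinds of absolute values: those given by the degree in each block, the Gauss norms at the finite places, and evaluation at generic points of the unit polycircle at the archimedean places. With Cauchy's inequality in the last case, we obtain an integer $L\preceq1$ such that $G$ has degree at most $Lk_i$ in the $i$-th block, and
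\[
h(G)\preceq h(F_w)+\log N+\sum_ik_i\Big(1+\sum_{j\notin I_i}h(g_{ij})\Big)\preceq U .
\]

By \eqref{index} and \eqref{sizes}, for large $C_*$ we can apply Theorem \ref{product} to $G$, with the degrees $Lk_i$ and some $\iota$ with $1/\iota\preceq1$. For some $i$, the projection of $x_i$ to $\Gm^{I_i}$ lies on a proper subvariety $Z$ with $\deg Z\preceq1$ and $k_i\eta(Z)\preceq U$. By (H2), there is a non-zero $g\in I(Z)$ with $\deg g\preceq1$ and $k_ih(g)\preceq U$. Its variables are algebraically independent on $Y_i$, so it satisfies \eqref{cut}. This proves the claim.
\end{proof}

\section{Algebraic interpolation}

We first transfer Theorem \ref{AV} to the box $Q$. Put $\varepsilon_0=c(\log D)^{-n(n-1)}$, where $c=c(n)\in(0,1]$ is sufficiently small.

\begin{lemma}\label{small}
Some $f\in\cL(O(\varepsilon_0^{-1})Q)\setminus I(X)$ vanishes at all $x\in X$ with $\norm x\le\varepsilon_0$.
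\end{lemma}

\begin{proof}
Let $\varphi$ be as in \eqref{isogeny}, let $\widetilde X=\varphi^{-1}(X)$ and $d=\dim X$, and put $\vartheta=E/\varepsilon_0$. Let $X_1$ be a component of $\widetilde X$. It is not a coset, and Theorem \ref{AV} applies to it with $\delta=2nE$, since $E\le D$. So some $g\notin I(X_1)$ of degree at most $\vartheta$ vanishes at the points of $X_1$ of height at most $1/\vartheta$. This set of points is invariant under the stabilizer $\Xi$ of $X_1$ in $\Ker\varphi$. We may therefore take $g$ to be an eigenvector for $\Xi$.

Then $X_1\cap Z(g)$ is $\Xi$-invariant, and $\widetilde X$ consists of $[\Ker\varphi:\Xi]$ translates of $X_1$. Hence
\[
\widetilde Y=(\Ker\varphi)\cdot(X_1\cap Z(g))
\]
is empty or of pure dimension $d-1$, and $\deg\widetilde Y\le\vartheta\deg\widetilde X$. By Theorem \ref{hilbert}, $H(\widetilde Y;\nu)<H(\widetilde X;\nu)$ for some $\nu\ll\vartheta$. Take a polynomial of degree at most $\nu$ that vanishes on $\widetilde Y$ but not on $\widetilde X$, and decompose it as in \eqref{split}. One of the $f_a$ vanishes on $\varphi(\widetilde Y)$ but not on $X$, and its support lies in $(\nu/E)Q$.

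Finally, if $y\in X_1$ and $x=\varphi(y)$, then $h(y)\le\sum h(y_j)=\norm x/(2E)$. So $\varphi(\widetilde Y)$ contains all $x\in X$ with $\norm x\le\varepsilon_0$.
\end{proof}

Next, fix an integer $k>K$, and let $N=H_X(kQ)$. Let $\cU$ be the image of $\cL(kQ)$ in $\Qb[X]$, and fix a generator $\omega$ of $\bigwedge^N\cU$. For an $N$-element set $A\subset kQ\cap\ZZ^n$, taken in some fixed order, define $p_A$ by $\bigwedge_{a\in A}x^a=p_A\omega$. Thus $p_A\ne0$ exactly when $A$ is a $k$-basis. For $u\in\Gm^n(\Qb)$ put
\[
p_A(u)=p_A\prod_{a\in A}u^{-a},\qquad\mu(u)=\frac1{kN}\,h\big((p_A(u))_A\big).
\]
The $p_A(u)$ are the corresponding Pl\"ucker coordinates of $u^{-1}X$.

\begin{lemma}\label{mumford}
Let $s_0=2^n(n+1)$. For all $u,u'\in\Gm^n(\Qb)$ the following hold.
\begin{itemize}
\item[(a)] Some $f\in\cL(kQ)\setminus I(X)$ vanishes at all $x\in X$ with $\norm{x/u}<\mu(u)-(\log N)/k$.
\item[(b)] $\gamma\norm{u/u'}\le\mu(u)+s_0\mu(u')$.
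\item[(c)] $\eta(u^{-1}X)\le(kD)^{O(1)}(1+\mu(u))$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Otherwise there are $N$ such points $x_1,\dots,x_N$ at which evaluation is injective on $\cU$. The minors $\det((x_i/u)^a)_{i,\,a\in A}$ are then a non-zero multiple of the family $(p_A(u))_A$. Expanding them gives $kN\mu(u)\le\log N!+k\sum_i\norm{x_i/u}$, a contradiction.

(b) By Lemma \ref{state} and Carath\'eodory's theorem, there are at most $s_0$ $k$-bases of $X$ whose barycentres have a convex hull containing $z+[-\gamma,\gamma]^n$. For each $v$, one of them, $A_v$, satisfies
\[
\langle\Log_v(u'/u),\beta(A_v)-z\rangle\ge\gamma\norm{\Log_v(u'/u)}_1 .
\]
Since $\sum_v\Log_v(u'/u)=0$, we get
\[
\mu(u)\ge\frac1{kN}\sum_v\log|p_{A_v}(u)|_v\ge\frac1{kN}\sum_v\log|p_{A_v}(u')|_v+\gamma\norm{u/u'}.
\]
Let $m_v=\max_A\log|p_A(u')|_v$. For each basis $A$, the numbers $m_v-\log|p_A(u')|_v$ are non-negative, and their sum over $v$ is $kN\mu(u')$ by the product formula. At most $s_0$ bases occur among the $A_v$, so $\sum_v\log|p_{A_v}(u')|_v\ge-s_0kN\mu(u')$.

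(c) By Cramer's rule, $I(u^{-1}X)\cap\cL(kQ)$ is spanned by polynomials whose non-zero coefficients are among the $\pm p_A(u)$. These have height at most $kN\mu(u)$, and $u^{-1}X$ is a component of their zero set. Starting from $\Gm^n$, we reach $u^{-1}X$ by at most $n$ applications of (H1).
\end{proof}

\begin{proposition}\label{key}
There are $C\ll1$ and $\varepsilon_1\gg\varepsilon_0$ with the following property. Let $\Gamma\subset\Gm^n(\Qb)$ be a subgroup of rank at most $r$, and let
\[
\Sigma=\{x\in X\mid\norm{x/y}\le\varepsilon_1\text{ for some }y\in\Gamma\}.
\]
Then some $f\notin I(X)$ with support in $C^{r+1}(\log D)^{n^2}Q$ vanishes on $\Sigma$.
\end{proposition}

\begin{proof}
Put $\alpha=\gamma/(4s_0+4)$ and $\varepsilon_1=\epsilon\alpha\varepsilon_0$, with $\epsilon$ as in Theorem \ref{vojta}. Since $N\le k^nD$, we can fix $k>K$ with
\[
(\log N)/k\le\alpha\varepsilon_0,\qquad k\ll(\log D)/\varepsilon_0 .
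\]
We may assume that $\Sigma\neq\emptyset$. Choose $u_0\in\Sigma$ with $\mu(u_0)\le\mu(u)+\alpha\varepsilon_0$ for all $u\in\Sigma$. Translating $X$ and $\Sigma$ by $u_0^{-1}$, we may assume that $u_0=\mathbf 1$. Every point of $\Sigma$ is now within distance $2\varepsilon_1$ of $\Gamma$.

Put $R(u)=\max(\norm u,\mu(\mathbf 1))$. By Lemma \ref{mumford}(b) and the choice of $u_0$,
\begin{equation}\label{growth}
\mu(u)+\alpha\varepsilon_0\ge4\alpha R(u)\qquad\text{for }u\in\Sigma .
\end{equation}
Lemma \ref{small} takes care of the points with $R(u)\le\varepsilon_0$, and $f_0$ takes care of $\Sigma\cap Z(f_0)$. The remaining points lie in the shells
\[
\Sigma_R=\{u\in\Sigma\setminus Z(f_0)\mid R\le R(u)\le2R\},\qquad R=\varepsilon_0,\,2\varepsilon_0,\,4\varepsilon_0,\dots
\]

\emph{Each shell needs $O(1)^r$ polynomials.}
The image of $\Gamma$ under $\Log$ spans a normed space $\mathcal W$ of dimension at most $r$. Consider a subset of $\Sigma_R$ whose points are at mutual distances greater than $\alpha R$. Moving each point by at most $2\varepsilon_1\le\alpha R/4$, we obtain an $\alpha R/2$-separated subset of the ball of radius $3R$ in $\mathcal W$. By comparing volumes, it has at most $(1+12/\alpha)^r$ elements.

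So $\Sigma_R$ is covered by that many balls of radius $\alpha R$ with centres $u\in\Sigma_R$. For such a centre, \eqref{growth} gives $\mu(u)-(\log N)/k\ge2\alpha R$. By Lemma \ref{mumford}(a), the points of $X$ in each ball are zeros of a single element of $\cL(kQ)\setminus I(X)$.

\emph{At most $O(1)^{r+1}\log D$ shells are non-empty.}
A non-empty shell has $2R\ge R_0:=\max(\varepsilon_0,\mu(\mathbf 1))$. Put $R_1=D^{C_*}\eta(X)+\mu(\mathbf 1)$. By Lemma \ref{mumford}(c), $R_1\le D^{O(1)}R_0$. So $O(\log D)$ non-empty shells have $R\le R_1$.

In the other shells $R(u)=\norm u>1$, and the unit vector $\Log(u)/\norm u$ is within $2\varepsilon_1\le\epsilon/8$ of $\mathcal W$. By the same volume argument, these points fall into $O(1)^{r+1}$ classes, in each of which the unit vectors differ by at most $\epsilon$. In a given class, choose $x_1$ with norm at most twice the infimum. Choose $x_{i+1}$ in the same way among the points of norm at least $D^{C_*}\norm{x_i}$. By Theorem \ref{vojta}, this process stops before $m$ points are chosen. Hence all norms in the class lie in fewer than $m$ intervals $[\norm{x_i}/2,D^{C_*}\norm{x_i}]$, and the class meets $O(\log D)$ shells.

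Let $f$ be the product of all the polynomials obtained. It does not vanish on $X$, which is irreducible. Its support lies in $O(1)^{r+1}k(\log D)Q$, and $k\log D\ll(\log D)^{n(n-1)+2}\le(\log D)^{n^2}$.
\end{proof}

We now return to an arbitrary variety and to the standard coordinates.

\begin{theorem}\label{interp}
Let $X\subset\Gm^n$ be an irreducible component of a variety defined over $\Qb$ in degree at most $\delta$, and assume that $X$ is not a coset. Let $\Gamma\subset\Gm^n(\Qb)$ be a subgroup of rank at most $r$, and put
\[
\Theta(\delta)=c_n^{r+1}\delta(\log3\delta)^{n^2}.
\]
Then $X\cap\Gamma(1/\Theta(\delta))$ lies in a hypersurface of degree at most $\Theta(\delta)$ which does not contain $X$.
\end{theorem}

\begin{proof}
We may assume that $\delta$ is an integer. Let $T$ be the identity component of the stabilizer of $X$, and let $\pi:\Gm^n\to\Gm^n/T$ be the quotient map. Let $\Lambda\subset\ZZ^n$ be the character lattice of the quotient torus. The variety $X'=\pi(X)$ has positive dimension and finite stabilizer, and $X=\pi^{-1}(X')$.

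Put $P=[-\delta,\delta]^n\cap(\Lambda\otimes\RR)$. Let $g\in I(X)$ be a polynomial of degree at most $\delta$. Grouping its exponents modulo $\Lambda$, we write $g=\sum x^a\pi^*g_a$ with $g_a\in\cL(P)$. As $X$ is $T$-invariant, each $g_a$ vanishes on $X'$. Hence $P$ isolates $X'$.

Proposition \ref{gap} gives a box $Q\subset O(1)P$ for $X'$. Then $D\ll\delta^n$. Moreover $\norm{\pi(y)}\ll\delta h(y)$ for every $y\in\Gm^n(\Qb)$, since $\norm{\pi(y)}$ is twice a sum of at most $n$ numbers $h(y^a)$ with $a\in Q\cap\Lambda$. For large $c_n$, the image of $X\cap\Gamma(1/\Theta(\delta))$ therefore lies in the set $\Sigma$ of Proposition \ref{key}, formed with $X'$ and $\pi(\Gamma)$. We pull back the resulting Laurent polynomial and clear its denominator.
\end{proof}

\section{Induction theorems}

The next proof follows the induction of \cite[Theorem 2.2]{AV09}.

\begin{proposition}\label{induction}
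Let $V$, $\Gamma$ and $\theta$ be as in Theorem \ref{main}, with $V$ and $\Gamma$ defined over $\Qb$. Let $W\subset V$ be irreducible and not contained in any coset lying in $V$. Then some polynomial of degree at most $\theta$ vanishes on $W\cap\Gamma(1/\theta)$ but not on $W$.
\end{proposition}

\begin{proof}
Put $\delta_0=\delta$ and $\delta_{j+1}=\Theta(\delta_j)$. By induction,
\[
\log3\delta_j\ll(r+1)\log3\delta,\qquad \delta_j\le O(1)^{r+1}\delta(\log3\delta)^{jn^2}\qquad(j\le n).
\]
So $\delta_0\le\dots\le\delta_n\le\theta$, if the constant in $\theta$ is large enough.

Suppose that the conclusion fails. We construct varieties $V=V_0\supset\dots\supset V_n\supset W$ such that $V_j$ is defined in degree at most $\delta_j$ and its components containing $W$ have dimension at most $n-j$.

Given $V_j$, let $X$ be a component containing $W$. By hypothesis it is not a coset. Theorem \ref{interp} gives $f_X\notin I(X)$, of degree at most $\delta_{j+1}$, which vanishes on $W\cap\Gamma(1/\theta)$. By our supposition $f_X$ vanishes on $W$. We obtain $V_{j+1}$ by adjoining all the $f_X$ to the equations of $V_j$.

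For $j=n$ we find that $W$ is a point, and hence a coset in $V$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Define the \emph{weight} of a finite list of irreducible varieties as the sum of the numbers $\theta^{\dim W}\deg W$ over its members. Suppose that a member $W$ is replaced by the components of $W\cap Z(f)$, where $f\notin I(W)$ has degree at most $\theta$. By B\'ezout's inequality, the weight does not increase.

Start from $\Gm^n$ and cut in this way by the equations of $V$, until all members lie in $V$. The final list contains the components of $V$. This proves the second inequality.

For the first, assume to begin with that $V$ and $\Gamma$ are defined over $\Qb$. Start from the components of $V$. Whenever a member is not contained in a coset lying in $V$, cut it by the polynomial of Proposition \ref{induction}. The process ends with a list that covers $V\cap\Gamma(1/\theta)$, and each of whose members lies in a coset contained in $V$.

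Let $B\in\cM(V,\Gamma(1/\theta))$. The set $\Gamma(1/\theta)$ is stable under multiplication by torsion points, so it meets $B$ in a dense subset. Thus $B$ lies in a member of the list, and it equals this member by maximality. The first inequality follows.

We deduce the complex case by specialization. First note that, for a coset $xT$ and a polynomial $f$ of degree at most $\delta$, the condition $xT\subset Z(f)$ involves $T$ only through the set of pairs of monomials of degree at most $\delta$ that agree on $T$. So if $xT$ is maximal in a variety defined in degree at most $\delta$, then $T$ belongs to a finite set $\mathcal T$ of subtori depending only on $n$ and $\delta$.

Take finitely many distinct elements $x_iT_i$ of $\cM(V,\Gamma)$, with $x_i\in\Gamma$. The equations of $V$, its components and the points $x_i$ are defined over a finitely generated $\Qb$-subalgebra of $\CC$. On a dense open subset of its spectrum, specialization to $\Qb$ preserves the decomposition of $V$ into components, their dimensions and degrees, and the distinctness of the $x_iT_i$. It also preserves the finitely many conditions $x_iT\not\subset V$, for $T\in\mathcal T$ with $T\supsetneq T_i$.

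The specialized cosets are therefore maximal, and their degrees are unchanged. They meet the group generated by the specialized $x_i$, which has rank at most $r$. The algebraic case applies to them, and the result follows since the finite family was arbitrary.
\end{proof}

\section{Proof of the bounds for polytopes}

\begin{proof}[Proof of Theorem \ref{polytope}]
Choose an integral box $Q$ containing $\Delta-\Delta$ and comparable to it, and let $E$ and $\varphi$ be as in \eqref{isogeny}. Then
\[
E\ll\vol(\Delta-\Delta)\ll\vol(\Delta).
\]
A lattice translate of $\Delta$ lies in $Q$, so $\widetilde V=\varphi^{-1}(V)$ is defined in degree at most $\delta=2nE$. The group $\widetilde\Gamma=\varphi^{-1}(\Gamma)$ has rank at most $r$.

For $B\in\cM(V,\Gamma)$, each component of $\varphi^{-1}(B)$ is a coset that maps onto $B$. It meets $\widetilde\Gamma$ and is maximal in $\widetilde V$. By \eqref{projection}, and Theorem \ref{main} applied to $\widetilde V$ and $\widetilde\Gamma$,
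\[
E^{n-1}\sum_B\deg_\Delta B\le\sum_B(2nE)^{\dim B}\deg\varphi^{-1}(B)\le\theta^n\le O(1)^{r+1}E^n(\log6nE)^{n^4}.
\]
Dividing by $E^{n-1}$ gives the theorem.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corsml}]
Apply Theorem \ref{polytope} to $Z(f)$ and to the group generated by the point $\alpha=(\alpha_1,\dots,\alpha_n)$. By multiplicative independence, a proper coset contains $\alpha^k$ for at most one integer $k$. Since $\deg_\Delta B\ge1$ for every coset $B$, the bound follows.
\end{proof}

\section{Example}\label{secex}

Let $V_0$ be the hyperplane $x_1+\dots+x_n=b$, with $b>0$. A point $x\in V_0$ with positive real coordinates is a maximal coset. Indeed, if $xT\subset V_0$, then the coordinates $x_j$ corresponding to any given non-trivial character of $T$ add up to zero. By positivity there are none, so $T$ is trivial.

Take $b=n$ and $x=\mathbf 1$, and pull back by an isogeny. We find that the hypersurface
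\[
x_1^{d_1}+\dots+x_n^{d_n}=n
\]
has at least $d_1\cdots d_n=n!\vol(\Delta)$ isolated torsion points, where $\Delta$ is its Newton polytope; compare the example in \cite{Mar15}. So the exponent $n$ in Theorem \ref{main}, the exponent $d+1$ in Corollary \ref{cordeg} and the exponent of the volume in Theorem \ref{polytope} cannot be lowered. The same holds for Corollary \ref{corsml}, where linear algebra allows us to prescribe $\card(\Delta\cap\ZZ^n)-1$ zeros.

Now take $b=1$ and $n$ sufficiently large. Bloom, Sawin, Schildkraut and Zhelezov \cite[Theorem 1.5]{BSSZ} construct, for infinitely many $l$, a subgroup of $\RR^\times$ of rank at most $l$ in which the equation of $V_0$ has at least $2^{nl}$ positive solutions. These solutions lie in a subgroup of $\Gm^n$ of rank at most $r=nl$. We pull them back by the $\delta$-th power map. Thus, for infinitely many $r$ and all $\delta\ge1$, the largest value of $\card\cM(V,\Gamma)$, over all $V$ defined in degree at most $\delta$ and all $\Gamma$ of rank at most $r$, lies between
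\[
2^r\delta^n\qquad\text{and}\qquad c_n^{r+1}\delta^n(\log3\delta)^{n^4}.
\]

\end{document}
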